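\documentclass[reqno,11pt,centertags]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\epsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Kotani--Last and Deift problems in the mean:\\ the Toda lattice at zero Lyapunov exponent}
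\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let an ergodic family of Jacobi matrices have a H\"older continuous integrated density of states and zero Lyapunov exponent on its spectrum. We prove that if the Toda flow preserves its law, then it is a measurable image of a rotation of a compact Abelian group. The spectrum may be singular. It follows that, stationary or not, such a matrix generates a solution of the Toda lattice which is mean almost periodic in space and time. This applies to the Fibonacci Hamiltonian. It also follows that the recurrence coefficients of almost every M\"obius image of the Cantor measure are almost periodic in logarithmic mean.
\end{abstract}

\section{Introduction}

\subsection{Ergodic Jacobi matrices and the Toda lattice. Setting of the problem}

Three well known conjectures, due to Kotani and Last, to Deift and to Mantica, predict that the coefficients of certain one-dimensional operators are almost periodic. We prove a rigidity theorem which gives a positive result in the direction of each of them, with almost periodicity understood in the mean.

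We consider bounded Jacobi matrices in $\ell^2(\bbZ)$,
\begin{equation}\label{jac}
Je_n=p_ne_{n-1}+q_ne_n+p_{n+1}e_{n+1},\qquad p_n\ge0,\quad q_n\in\bbR .
\end{equation}
The shifted matrix $\cS J$ has coefficients $p_{n+1},q_{n+1}$, and $\mu_J$ is the spectral measure of $J$ at $e_0$. An \textit{ergodic family} is a uniformly bounded random matrix \eqref{jac} whose law is invariant and ergodic under $\cS$, with $\log p_0$ integrable. Its \textit{density of states} is the measure $\bbE\mu_J$, and its \textit{Lyapunov exponent} is given by the Thouless formula
\begin{equation}\label{thouless}
L(z)=\bbE\int\log|z-x|\,d\mu_J(x)-\bbE\log p_0 .
\end{equation}

The \textit{Kotani--Last conjecture} said that an ergodic family with absolutely continuous spectrum is almost periodic. It was disproved by Avila \cite{A}, some of whose examples are even weakly mixing, and by Volberg and Yuditskii \cite{VY}. The latter authors work with resolvent domains of Widom type. Under two further assumptions they show that almost periodicity is equivalent to the Direct Cauchy Theorem; sufficiency goes back to Sodin and Yuditskii \cite{SY}. They also find that a part of the conjecture survives: their families are always obtained by sampling \textit{measurable} functions along a rotation of a compact Abelian group. See \cite{DLS} for recent work on almost periodicity within this theory. We ask for a general principle behind this weaker rigidity, one that does not depend on the Widom condition.

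\textit{Deift's problem} \cite{De} asks whether almost periodic initial data for the KdV equation produce solutions that are almost periodic in time. In general they do not \cite{CKV}. The same question is asked for the Toda lattice
\begin{equation}\label{toda}
\dot p_n=\tfrac12p_n(q_n-q_{n-1}),\qquad \dot q_n=p_{n+1}^2-p_n^2 .
\end{equation}
Here the answer is positive for reflectionless data with absolutely continuous spectrum on a sufficiently thick set \cite{ViY,BDLV}.

\textit{Mantica's conjecture} \cite{M1,M2} says that the recurrence coefficients of the polynomials orthogonal with respect to the Cantor measure, and to similar measures, are asymptotically almost periodic. It is supported by computations, see also Kr\"uger and Simon \cite{KS}, and by theorems on Julia sets \cite{PVY}.

A real set whose complement is of Widom type has positive Lebesgue measure. Thus the function theory of \cite{SY,VY} does not reach the Cantor set or the spectrum of a quasicrystal. We use a conservation law of \eqref{toda} in its place.

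\subsection{Stationary families: class $\cM(E)$. Main result}

Let $E=[b_0,a_0]\setminus\bigcup_{j\ge1}(a_j,b_j)$ be a compact set of positive capacity, with gaps $(a_j,b_j)$. Let $\omega$ be its equilibrium measure and
\begin{equation}\label{green}
G(z)=\int\log|z-x|\,d\omega(x)-\log\capa E
\end{equation}
the Green function of $\Omega=\bar\bbC\setminus E$ with pole at infinity.

\begin{definition}
We call $E$ a \textit{H\"older set} if $G(z)\le C\dist(z,E)^\alpha$ for some $C,\alpha>0$ and all $z\in\bbC$.
\end{definition}

All uniformly perfect sets are H\"older sets, see e.g.\ \cite{CT}. This includes the homogeneous sets of \cite{SY} and the middle third Cantor set.

Let $\cX(E)$ be the set of all matrices \eqref{jac} with spectrum contained in $E$. It is compact in the topology of convergence of each coefficient. The shift and the Toda flow act on it and commute.

\begin{definition}
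$\cM(E)$ is the set of probability measures $\bbP$ on $\cX(E)$ that are invariant under the shift and under the flow \eqref{toda}, and satisfy
\begin{equation}\label{zero}
\bbE\log p_0=\log\capa E .
\end{equation}
\end{definition}

Compare \eqref{thouless} with \eqref{green}. For a H\"older set, \eqref{zero} means that $L=G$, that is, \textit{the Lyapunov exponent vanishes on the spectrum}; see Lemma \ref{lkot}. If an ergodic family has a H\"older continuous integrated density of states, then $L$ is H\"older continuous. If in addition $L=0$ on the spectrum $E$, then $E$ is a H\"older set and \eqref{zero} holds. By the Ishii--Pastur theorem and continuity of $L$, this additional condition is fulfilled when the spectrum is purely absolutely continuous.

A \textit{Bohr set} in $\bbZ\times\bbR$ is a set $\{\gamma:|\chi_i(\gamma)-1|<\eta,\ 1\le i\le k\}$, where $\eta>0$ and the $\chi_i$ are continuous characters. It is relatively dense, and it meets each of the two axes in a relatively dense set. We write $p_n(t),q_n(t)$ for the solution of \eqref{toda} with initial value $J$.

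\begin{theorem}\label{thmain}
Let $E$ be a H\"older set. For every $\e>0$ there is a Bohr set $B(E,\e)\subset\bbZ\times\bbR$ such that
\begin{equation}\label{main}
\bbE\big(|p_m(\tau)-p_0|+|q_m(\tau)-q_0|\big)\le\e
\end{equation}
for all $(m,\tau)\in B(E,\e)$ and all $\bbP\in\cM(E)$.

Moreover, for every $\bbP\in\cM(E)$ the common eigenfunctions of the shift and the Toda flow span $L^2(\bbP)$. If $E$ is nowhere dense, the eigenvalues belong to the group generated by the characters $e^{2\pi i(m\omega_j+\tau\eta_j)}$, $j\ge1$. Here $\omega_j=\omega([b_j,a_0])$, and the numbers $\eta_j$, given by \eqref{eta}, also depend only on $E$.
\end{theorem}

If $\bbP$ is ergodic for the shift, then by the Halmos--von Neumann theorem it is a measurable image of a rotation of a compact Abelian group. This is the conclusion of the Kotani--Last conjecture, with measurable sampling functions in place of continuous ones.

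The next two theorems concern individual matrices and assume no invariance.

\begin{theorem}\label{thtoda}
Let $J$ be a bounded Jacobi matrix with $p_n>0$ whose essential spectrum $E$ is a H\"older set, and let
\begin{equation}\label{reg}
\lim_{N\to\infty}(p_{-N}\cdots p_N)^{1/2N}=\capa E .
\end{equation}
Then the solution of the Toda lattice with initial value $J$ is mean almost periodic in space and time. Namely, for $(m,\tau)\in B(E,\e)$,
\begin{multline*}
\limsup_{T\to\infty}\frac1{4T^2}\sum_{|n|\le T}\int_{-T}^T\big(|p_{n+m}(t+\tau)-p_n(t)|\\
+|q_{n+m}(t+\tau)-q_n(t)|\big)\,dt\le\e .
\end{multline*}
\end{theorem}

In particular there is a relatively dense set of almost periods $(0,\tau)$ in time alone. By the ergodic theorem, the result applies to almost every member of an ergodic family with H\"older integrated density of states and zero Lyapunov exponent on the spectrum. An example is the \textit{Fibonacci Hamiltonian}
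$$
p_n=1,\qquad q_n=\lambda\,\mathbf 1_{[1-\vartheta,1)}(n\vartheta+\xi\bmod1),\qquad \vartheta=\tfrac{\sqrt5-1}2 .
$$
Its spectrum is a Cantor set of zero length on which $L=0$ \cite{Su}, and its integrated density of states is H\"older continuous \cite{DKL,DG}. Theorem \ref{thtoda} holds for it at every $\lambda>0$ and every $\xi$.

A probability measure $\nu$ with support $E$ is \textit{regular} \cite{ST} if its recurrence coefficients satisfy $(p_1\cdots p_n)^{1/n}\to\capa E$. For real $s$ with $1/s\notin E$, let $\nu_s$ and $E_s$ be the images of $\nu$ and $E$ under the map $x\mapsto x/(1-sx)$. Up to affine maps, these are all the M\"obius images of $\nu$ with compact support, with at most one exception.

\begin{theorem}\label{thop}
Let $\nu$ be a regular measure whose support $E$ is a H\"older set. For Lebesgue almost every $s$ with $1/s\notin E$, the recurrence coefficients $p_n,q_n$ of $\nu_s$ are almost periodic in logarithmic mean. Namely, for every $\e>0$ and every $m$ with $(m,0)\in B(E_s,\e)$,
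$$
\limsup_{N\to\infty}\frac1{\log N}\sum_{|m|<n\le N}\frac{|p_{n+m}-p_n|+|q_{n+m}-q_n|}{n}\le\e .
$$
\end{theorem}

The Cantor measure is regular \cite{KS}, so the theorem applies to it.

The plan of the proof of Theorem \ref{thmain} is the following. Every real analytic function $g$ generates an isospectral flow, and the speed of this flow in the mean is bounded by the standard deviation of $\int g\,d\mu_J$. We show that stationarity under the single flow \eqref{toda} determines the measure $\bbE\,\mu_J\otimes\mu_J$ in terms of $E$. Hence all these flows are controlled by one Hilbert seminorm, common to the whole class $\cM(E)$. Next, the time one map for $g=\log|x-z|^2$ approaches the shift as $z\to E$. We may therefore reduce $g$ modulo integer combinations of such functions. The Main Lemma shows that $\mu_J$ is spread out, and after the reduction only finitely many coordinates matter, up to $\e$.

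\begin{remark}
In the setting of \cite{VY} stationarity is automatic. The Toda flow preserves the reflectionless class \cite{R}, and that class carries only one shift invariant measure. Our hypotheses involve no Widom condition, no absolute continuity and no independence of the frequencies $\omega_j$. On the other hand, the Green function of a Widom domain need not be H\"older continuous.
\end{remark}

\begin{remark}
None of the three theorems asserts uniform almost periodicity. Theorem \ref{thop} does not decide whether $s=0$ is exceptional, so it does not settle Mantica's conjecture for the Cantor measure in its usual coordinate.
\end{remark}

\begin{remark}
Several tools are borrowed. The factorization method for infinite Toda flows is due to Deift, Li and Tomei \cite{DLT}, and such flows on ergodic families were studied by Knill \cite{Kn}. Lemma \ref{lkot} is standard in Kotani theory and potential theory \cite{S1,S2}. Empirical measures of regular matrices were used by Kr\"uger \cite{Kr}. Lemma \ref{ltwo} is a stationary form of the div--curl argument \cite{T} and of bilinear virial identities \cite{PV}; averages of this kind over finite gap tori appear in Whitham theory \cite{FFM}. The Main Lemma is proved by hole filling, and Lemma \ref{lgreen} is close to results of Carleson and Totik \cite{CT}. The principle used in Section \ref{secop}, that an expanding curve acquires additional invariance, is familiar from homogeneous dynamics \cite{Sh}.
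\end{remark}

\section{Green function, Weyl functions and flows}

From now on $E$ is a H\"older set. Up to the end of Section \ref{secap}, positive constants $c,C$ depend only on $E$. We put $\bar q=\int x\,d\omega$.

\subsection{The Green function near the boundary}

For $x\in E$ let
$$
n_x(r)=\omega([x-r,x+r]),\qquad N_x(r)=\int_0^rn_x(u)\frac{du}u=\int\log^+\frac r{|s-x|}\,d\omega(s).
$$
Since $G(x)=0$, Jensen's formula shows that $N_x(r)$ is the mean value of $G$ on the circle $|z-x|=r$. Thus $0<N_x(r)\le Cr^\alpha$ and $N_x(1)\ge c$.

\begin{lemma}\label{lgreen}
Let $x,y\in E$, $0<r\le1$ and $|y-x|\le4r$. Then
\begin{equation}\label{doubling}
n_x(2r)+N_y(r)\le CN_x(r)
\end{equation}
and
\begin{equation}\label{wiener}
\int_r^1\frac{n_x(2u)-n_x(u)}{N_x(u)}\frac{du}u\ge c\log\frac1r-C .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{green}, $G$ increases with $|\Im z|$. So its maximum on the disc $|z-x|\le5r$ is at most its maximum on the segment $|\Re z-x|\le5r$, $\Im z=5r$. By Harnack's inequality the latter is at most $C$ times the minimum of $G$ on the arc $\{x+re^{i\phi}:\pi/4\le\phi\le3\pi/4\}$. Hence $G\le CN_x(r)$ on the disc. This bounds $N_y(r)$ and $N_x(4r)$. Since $n_x(2r)\log2\le N_x(4r)$, we get \eqref{doubling}.

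In \eqref{wiener} we may assume that $r$ is small, and we omit the index $x$. By Fubini's theorem and monotonicity of $N$, the left side is at least $\log2\int_{2r}^1dn/N$. Integration by parts, \eqref{doubling} and the Cauchy--Schwarz inequality give
$$
\int_{2r}^1\frac{dn}N=\frac nN\Big|_{2r}^1+\int_{2r}^1\frac{n^2}{N^2}\frac{du}u\ge-C+\frac{\big(\log N(1)-\log N(2r)\big)^2}{\log\frac1{2r}} .
$$
It remains to use $\log N(1)-\log N(2r)\ge\alpha\log\frac1r-C$.
\end{proof}

In particular $n_x(r)\le Cr^\alpha$. Therefore the functions
\begin{equation}\label{gz}
g_z(x)=\log|x-z|^2
\end{equation}
are bounded in $L^4(\omega)$ for bounded $z$. By Vitali's theorem, \textit{the map $z\mapsto g_z$ is continuous from $\bbC$ to $L^2(\omega)$}.

\subsection{Weyl functions and the Lyapunov exponent}

Let $\Im z>0$. Denote by $J_I$ the restriction of $J$ to an interval $I\subset\bbZ$, and put
$$
m_+=\big((J_{[1,\infty)}-z)^{-1}\big)_{11},\qquad m_-=\big((J_{(-\infty,-1]}-z)^{-1}\big)_{-1,-1},
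$$
$M_+=p_1^2m_+$ and $M_-=p_0^2m_-$. Since $m_\pm$ are Cauchy transforms of probability measures,
\begin{equation}\label{mbounds}
|m_\pm|^2\le\frac{\Im m_\pm}{\Im z},\qquad \frac{\Im z}{\Im m_\pm}\le(|z|+\|J\|)^2 .
\end{equation}
Let $R_{kn}$ be the entries of $(J-z)^{-1}$ and $R=R_{00}$. The Schur complement formula gives
\begin{equation}\label{schur}
\begin{gathered}
-1/R=z-q_0+M_++M_-,\qquad p_1^2R_{11}=M_++M_+^2R,\\
p_1R_{01}=-M_+R,\qquad p_0R_{-1,0}=-M_-R .
\end{gathered}
\end{equation}
When all $p_n$ are positive we set
$$
\theta_\pm=1+\frac{\Im z}{\Im M_\pm}\ge1 .
$$

\begin{lemma}\label{lkot}
Every shift invariant probability measure on $\cX(E)$ satisfies $\bbE\log p_0\le\log\capa E$. In the case of equality,
\begin{equation}\label{kotani}
\bbE\mu_J=\omega,\qquad \bbE\log\theta_\pm=2G(z),
\end{equation}
and for every continuous function $\phi$
\begin{equation}\label{erg}
\frac1N\sum_{n=0}^{N-1}\phi(J)_{nn}\to\int\phi\,d\omega\quad\text{almost surely}.
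\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\log p_0$ is integrable. By Cramer's rule,
$$
\det(J_{[1,N]}-z)^{-1}=\prod_{k=1}^N\big((J_{[k,N]}-z)^{-1}\big)_{kk}.
$$
All factors are bounded and bounded away from zero, and the $k$-th one is uniformly close to $m_+\circ\cS^{k-1}$ when $N-k$ is large. The mean of the normalized eigenvalue counting measure of $J_{[1,N]}$ tends to $\bbE\mu_J$. Thus the function \eqref{thouless} equals $-\bbE\log|p_1m_+|$. From $-1/m_+=z-q_1+M_+\circ\cS$ we have
$$
\Im M_+=|p_1m_+|^2\,(\Im z+\Im M_+\circ\cS).
$$
Taking logarithms and expectations gives $\bbE\log\theta_+=2L(z)$. The same holds for $\theta_-$.

In particular $L\ge0$ in $\Omega$. The function $L-G$ is harmonic in $\Omega$, and $G\to0$ at the boundary. Hence $L-G\ge0$. Its value at infinity is $\log\capa E-\bbE\log p_0$. If this value is zero, then $L=G$ in $\Omega$, and \eqref{kotani} follows.

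In that case equality also holds for the measure conditioned on any shift invariant set, since the inequality holds for the set and for its complement. So the conditional expectation of $\phi(J)_{00}$ on the invariant sets is $\int\phi\,d\omega$, and \eqref{erg} is the ergodic theorem.
\end{proof}

The quantity $\bbE\log p_0$ is upper semi-continuous under weak convergence of measures. The Toda flow is continuous, as we check next. Therefore the lemma implies that $\cM(E)$ is \textit{compact}.

\subsection{Isospectral flows and triangular factorization}

Let $\cA$ be the space of real-valued real analytic functions on $\bbR$. For $g\in\cA$ consider the system
\begin{equation}\label{flow}
\begin{aligned}
\dot p_n&=\tfrac12p_n\big(g(J)_{nn}-g(J)_{n-1,n-1}\big),\\
\dot q_n&=p_{n+1}g(J)_{n,n+1}-p_ng(J)_{n-1,n}.
\end{aligned}
\end{equation}
For $g(x)=x$ it is \eqref{toda}. Let $T_g$ be its time one map. Call an operator \textit{admissible} if it and its inverse are bounded and lower triangular, with positive diagonal.

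\begin{lemma}\label{lflow}
The maps $T_g$ are defined for all bounded $J$, are continuous on bounded sets with respect to convergence of coefficients, and commute with $\cS$. Moreover, $T_fT_g=T_{f+g}$. There is a unique admissible $\Lambda$ with $\Lambda\Lambda^*=e^{g(J)}$, and
\begin{equation}\label{factor}
T_gJ=\Lambda^{-1}J\Lambda,\qquad p_n(T_gJ)=p_n\frac{\Lambda_{nn}}{\Lambda_{n-1,n-1}} .
\end{equation}
\end{lemma}

\begin{proof}
Polynomials approximate $g$ at a geometric rate on every interval. Hence the entries of $g(J)$ decay exponentially away from the diagonal, uniformly for bounded $J$. So the lower triangular real matrix $A$ with $A+A^*=g(J)$ is bounded. The commutator $[J,A]$ is symmetric, since $J$ commutes with $A+A^*$, and it vanishes above the first superdiagonal. A computation of its entries shows that \eqref{flow} is the equation $\dot J=[J,A]$.

The right side of \eqref{flow} is locally Lipschitz in $\ell^\infty$, so there is a local solution $J(t)$. Solve $\dot\Lambda=\Lambda A(t)$, $\Lambda(0)=I$. Then $\Lambda$ is admissible and $\Lambda J(t)\Lambda^{-1}$ is constant. The spectrum, and hence the norm, of $J(t)$ is preserved, and the solution is global. Picard iterates are continuous with respect to convergence of coefficients and converge uniformly for small times. This gives continuity of $T_g$. Further,
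$$
(\Lambda\Lambda^*)^{\cdot}=\Lambda g(J(t))\Lambda^*=g(J)\Lambda\Lambda^*,\qquad \dot\Lambda_{nn}=\tfrac12g(J(t))_{nn}\Lambda_{nn}.
$$
This proves $\Lambda\Lambda^*=e^{g(J)}$ at $t=1$ and \eqref{factor}.

The quotient of two admissible factors of the same operator is admissible and unitary, so it is $I$. If $\Lambda_1$ is the factor of $e^{g(J)}$ and $\Lambda_2$ is the factor of $e^{f(T_gJ)}$, then $\Lambda_1\Lambda_2$ is the factor of $e^{(f+g)(J)}$. This is the group law.
\end{proof}

\begin{corollary}\label{cinv}
Every $T_g$ maps $\cM(E)$ onto itself.
\end{corollary}

\begin{proof}
It preserves the spectrum and commutes with the shift and with the Toda flow. By \eqref{factor} it changes $\log p_0$ by the coboundary of a bounded function.
\end{proof}

Note that $T_g$ need not preserve an individual measure $\bbP\in\cM(E)$.

\section{Two-point function of the spectral measure}

Fix $\bbP\in\cM(E)$. Our object in this section is the probability measure
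$$
K=\bbE\,\mu_J\otimes\mu_J
$$
on $E\times E$. Both of its marginals are equal to $\omega$. Define a function $v$ by
$$
v(x)\,d\omega(x)=\bbE\,(x-q_0)\,d\mu_J(x).
$$
Since $q_0=\int x\,d\mu_J$, we have $|v|\le a_0-b_0$ and $\int v\,d\omega=0$.

\subsection{Conservation law}

\begin{lemma}\label{ltwo}
We have
\begin{equation}\label{two}
(y-x)\,dK(x,y)=\big(v(y)-v(x)\big)\,d\omega(x)\,d\omega(y).
\end{equation}
\end{lemma}

\begin{proof}
For a continuous function $\phi$ put
$$
\rho_n(\phi)=\phi(J)_{nn},\qquad j_n(\phi)=p_n\phi(J)_{n-1,n}.
$$
Computing $(J\phi(J))_{00}$ we find
\begin{equation}\label{current}
j_0(\phi)+j_1(\phi)=\int(x-q_0)\phi\,d\mu_J,\qquad \bbE j_n(\phi)=\frac12\int\phi v\,d\omega .
\end{equation}
Let $\phi,\psi$ be polynomials. Under the Toda flow $\phi(J)^{\cdot}=[\phi(J),A]$, and the diagonal of this equation is $\dot\rho_n=j_{n+1}-j_n$. Set
$$
c_n=\bbE\big[\rho_0(\phi)j_n(\psi)-j_1(\phi)\rho_n(\psi)\big].
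$$
By shift invariance $\bbE j_1(\phi)\rho_{n+1}(\psi)=\bbE j_0(\phi)\rho_n(\psi)$. Therefore
$$
c_{n+1}-c_n=\bbE\big[\rho_0(\phi)\dot\rho_n(\psi)+\dot\rho_0(\phi)\rho_n(\psi)\big]=0,
$$
because $\bbP$ is invariant under the flow. So $c_n$ does not depend on $n$.

Write $c_n=\bbE[\rho_{-n}(\phi)j_0(\psi)-j_1(\phi)\rho_n(\psi)]$ and average in $n$. By \eqref{erg}, which holds for negative indices as well,
$$
2c_n=\iint\phi(x)\psi(y)\big(v(y)-v(x)\big)\,d\omega(x)\,d\omega(y).
$$
On the other hand,
\begin{align*}
c_0+c_1&=\bbE\big[\rho_0(\phi)\big(j_0(\psi)+j_1(\psi)\big)-\big(j_0(\phi)+j_1(\phi)\big)\rho_0(\psi)\big]\\
&=\iint\phi(x)\psi(y)(y-x)\,dK(x,y),
\end{align*}
since the terms with $q_0$ coming from \eqref{current} cancel.
\end{proof}

\subsection{The function $v$ depends only on $E$}

\begin{lemma}\label{lvel}
For all $s\in E$
\begin{equation}\label{vel}
\int\log|s-x|\,v(x)\,d\omega(x)=\bar q-s .
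\end{equation}
\end{lemma}

\begin{proof}
Let $\Im z>0$. The equation $((J-z)^{-1})^{\cdot}=[(J-z)^{-1},A]$ for the Toda flow gives
$$
\dot R=p_1R_{01}-p_0R_{-1,0},\qquad (p_1R_{01})^{\cdot}=p_1^2(R_{11}-R).
$$
By \eqref{schur} these relations become
\begin{equation}\label{riccati}
\dot R=(M_--M_+)R,\qquad \dot M_+=M_+^2+(z-q_0)M_++p_1^2 .
\end{equation}
Let a prime denote the derivative in $z$. Then
$$
(RM_+')^{\cdot}=RM_+'\,(z-q_0+M_++M_-)+RM_+=-M_+'-p_1R_{01}.
$$
The left side has zero mean. By \eqref{current} with $\phi(x)=1/(x-z)$ we get $2\bbE M_+'=\int v\,d\omega/(z-x)$. Hence
$$
2\bbE M_+=\int\log(z-x)\,v(x)\,d\omega(x),
$$
as both sides vanish at infinity. Thus the function
$$
H(z)=\int\log|z-x|\,v(x)\,d\omega(x)+\Re z-\bar q,
$$
which is continuous on $\bbC$, equals $\Re\bbE(2M_++z-q_0)$ in the upper half-plane.

The imaginary part of the second equation in \eqref{riccati} is
$$
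(\log\Im M_+)^{\cdot}=\Re(2M_++z-q_0)+\Im z\,\frac{\Re m_+}{\Im m_+}.
$$
The right side is bounded for fixed $z$, and $\log\Im M_+$ is integrable. So both sides have zero mean. Let $\dist(z,E)\le1$. By \eqref{mbounds},
$$
\Big(\Im z\,\frac{\Re m_+}{\Im m_+}\Big)^2\le\frac{\Im z}{\Im m_+}\le C\min\Big(1,\frac{\Im z}{\Im M_+}\Big)\le C\log\theta_+ .
$$
Now \eqref{kotani} gives $|H(z)|\le C\sqrt{G(z)}$. Therefore $H=0$ on $E$.
\end{proof}

\begin{corollary}\label{cuniv}
The function $v$ and the measure $K$ are the same for all $\bbP\in\cM(E)$.
\end{corollary}

\begin{proof}
If $v_1,v_2$ correspond to two measures, then the potential of $(v_1-v_2)\omega$ is continuous and vanishes on $E$ and at infinity. Hence it is zero and $v_1=v_2$. Formula \eqref{two} determines $K$ off the diagonal. The part on the diagonal is then determined by the marginal $\omega$.
\end{proof}

The time frequencies in Theorem \ref{thmain} are
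\begin{equation}\label{eta}
\eta_j=\frac12\int_{[b_j,a_0]}v\,d\omega .
\end{equation}
For real $g\in L^2(\omega)$ we define
\begin{equation}\label{norm}
\|g\|_*^2=\bbE\Big(\int g\,d\mu_J-\int g\,d\omega\Big)^2=\iint g(x)g(y)\,dK-\Big(\int g\,d\omega\Big)^2 .
\end{equation}
This is a Hilbert seminorm. It vanishes on constants, satisfies $\|g\|_*\le\|g\|_{L^2(\omega)}$, and by the corollary it \textit{does not depend on} $\bbP$.

\section{Estimate near the diagonal}

\begin{lemma}[Main Lemma]\label{lmain}
There is $\delta\in(0,1)$ such that for all $r>0$
\begin{equation}\label{corr}
K\{(x,y):|x-y|\le r\}\le Cr^\delta .
\end{equation}
\end{lemma}

\begin{proof}
Write $dK(x,y)=d\omega(x)\,dK_x(y)$ with probability measures $K_x$. By \eqref{two}, for $\omega$-almost every $x\in E$,
$$
(y-x)\,dK_x(y)=\big(v(y)-v(x)\big)\,d\omega(y).
$$
Fix such a point and take it as the origin of the real line. By \eqref{green} and \eqref{vel},
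$$
\int y\log|s-y|\,dK_0(y)=\mathrm{const}-s,\qquad s\in E .
$$
We subtract the value at $s=0$ and divide by $s$. The result is
\begin{equation}\label{kappa}
\int\varkappa(s/y)\,dK_0(y)=0,\quad s\in E\setminus\{0\},\qquad \varkappa(u)=1+\frac{\log|1-u|}u,
\end{equation}
where $\varkappa(\infty)=1$ accounts for a possible atom of $K_0$ at the origin.

Let $0<r\le1$ and $r<|s|\le2r$. The definition of $\varkappa$ gives
\begin{align*}
\varkappa(s/y)&\ge1-\tfrac14\log5>\tfrac12&&\text{for }|y|\le r/4,\\
|\varkappa(s/y)|&\le C\Big(1+\log^+\frac r{|s-y|}\Big)&&\text{for }r/4<|y|<4r,\\
|\varkappa(s/y)|&\le 2r/|y|&&\text{for }|y|\ge4r .
\end{align*}
We integrate \eqref{kappa} over $r<|s|\le2r$ with respect to $d\omega(s)$ and use \eqref{doubling}. This yields
\begin{equation}\label{hole}
\big(n_0(2r)-n_0(r)\big)K_0\{|y|\le r/4\}\le CN_0(r)\int_{|y|>r/4}\frac r{4|y|}\,dK_0(y).
\end{equation}
Consider the positive concave function
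$$
F(r)=\int\min\Big(1,\frac r{4|y|}\Big)\,dK_0(y).
$$
For almost every $r$ the integral in \eqref{hole} equals $rF'(r)$, and $F(r)=K_0\{|y|\le r/4\}+rF'(r)$. Using \eqref{doubling} once more, we obtain
$$
\frac{rF'(r)}{F(r)}\ge c\,\frac{n_0(2r)-n_0(r)}{N_0(r)} .
$$
Integrate from $r$ to $1$ against $du/u$. Since $F(1)\le1$, \eqref{wiener} gives $F(r)\le Cr^\delta$. Thus $K_x\{|y-x|\le r/4\}\le Cr^\delta$ with constants independent of $x$. We may decrease $\delta$ to have $\delta<1$, and \eqref{corr} follows.
\end{proof}

\begin{remark}
In particular $K$ gives no mass to the diagonal. So for $\bbP\in\cM(E)$ almost every matrix has no eigenvalues. If $|E|=0$, its spectrum is purely singular continuous.
\end{remark}

Fix a real number $\beta$. For $l\ge0$ let $\cD_l$ be the finite family of those intervals $[\beta+k2^{-l},\beta+(k+1)2^{-l})$, $k\in\bbZ$, that meet $E$. If $E$ is nowhere dense, we use Baire's theorem to choose $\beta$ so that no endpoint lies in $E$. Pick a point $x_I\in I\cap E$ in each interval. For $I\in\cD_l$, $l\ge1$, let $\hat I\in\cD_{l-1}$ be the interval containing $I$, and put, see \eqref{gz},
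$$
f_I=g_{x_I}-g_{x_{\hat I}} .
$$

\begin{corollary}\label{csquare}
$\Big(\sum_{I\in\cD_l}\|f_I\|_*^2\Big)^{1/2}\le C2^{-l\delta/2}$.
\end{corollary}

\begin{proof}
Let $h=2^{1-l}$, and let $U_I(r)$ be the closed $r$-neighborhood of the set $\{x_I,x_{\hat I}\}$. If $x$ is at distance $u$ from this set, then
$$
|f_I(x)|\le2\log\Big(1+\frac hu\Big)=2\int_u^\infty\frac h{h+r}\frac{dr}r .
$$
Hence
$$
\int|f_I|\,d\mu_J\le2\int_0^\infty\mu_J(U_I(r))\frac h{h+r}\frac{dr}r .
$$
The set $U_I(r)$ is a union of two intervals of length $2r$. A point belongs to at most $C(1+r/h)$ of these intervals as $I$ runs over $\cD_l$. So, by \eqref{corr},
$$
\sum_{I\in\cD_l}\bbE\,\mu_J(U_I(r))^2\le C(1+r/h)\,r^\delta .
$$
By Minkowski's inequality the quantity in question is at most
$$
C\int_0^\infty(1+r/h)^{-1/2}\,r^{\delta/2}\,\frac{dr}r\le Ch^{\delta/2}.
$$
The integral converges because $0<\delta<1$.
\end{proof}

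\section{Almost periods. Proof of the main theorem}\label{secap}

\subsection{The shift as a limit of isospectral flows}

The Abelian group $\bbZ\times\cA$ acts on $\cX(E)$ by the maps $\cS^mT_g$. We measure the size of its elements by
$$
d(m,g)=\sup_{\bbP\in\cM(E)}\bbE\,\big|\log p_0(\cS^mT_gJ)-\log p_0(J)\big| .
$$
By Corollary \ref{cinv},
\begin{equation}\label{subadd}
d(-m,-g)=d(m,g),\qquad d(m+m',g+g')\le d(m,g)+d(m',g').
\end{equation}

\begin{lemma}\label{lspeed}
For $g\in\cA$ we have $d(0,g)\le\|g\|_*$.
\end{lemma}

\begin{proof}
By \eqref{flow},
$$
\log p_0(T_gJ)-\log p_0(J)=\frac12\int_0^1\big(g(T_{tg}J)_{00}-g(T_{tg}J)_{-1,-1}\big)\,dt .
$$
The law of $T_{tg}J$ belongs to $\cM(E)$ for every $t$. Hence each of the two terms has mean $\int g\,d\omega$ and standard deviation $\|g\|_*$.
\end{proof}

The measure changes along the flow in this proof. This is why Corollary \ref{cuniv} is needed, and an estimate such as \eqref{corr} alone would not suffice.

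\begin{lemma}\label{lshift}
For $\Im z>0$ we have $d(-1,g_z)\le2G(z)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the admissible factor of $e^{g_z(J)}=(J-\bar z)(J-z)$. The operator $\Lambda^*$ maps each space $\ell^2((-\infty,n])$ onto itself, and $\|\Lambda^*u\|=\|(J-z)u\|$. Therefore
$$
\Lambda_{nn}^2=\min\big\{\|(J-z)u\|^2:\ u\in\ell^2((-\infty,n]),\ u_n=1\big\}.
$$
For such a vector, $(J-z)u=p_{n+1}e_{n+1}+w$ with $w=(J_{(-\infty,n]}-z)u$. The only constraint on $w$ is $\langle w,(J_{(-\infty,n]}-\bar z)^{-1}e_n\rangle=1$. For $n=-1$ the least value of $\|w\|^2$ is thus $\Im z/\Im m_-$, so that $\Lambda_{-1,-1}^2=p_0^2\theta_-$. In the same way $\Lambda_{00}^2=p_1^2\,\theta_-\circ\cS$. By \eqref{factor},
$$
\log p_0(T_{g_z}J)-\log p_0(\cS J)=\tfrac12\big(\log\theta_-\circ\cS-\log\theta_-\big).
$$
Both logarithms are nonnegative and have mean $2G(z)$, by \eqref{kotani}.
\end{proof}

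For a finite real measure $\sigma$ on $E$ put
$$
U^\sigma=\int g_y\,d\sigma(y)\in L^2(\omega).
$$
By a \textit{divisor of degree $m$} we mean a finite sum $D=\sum n_i\delta_{x_i}$ with $x_i\in E$, $n_i\in\bbZ$ and $\sum n_i=m$.

\begin{corollary}\label{cdiv}
Let $(m,\tau)\in\bbZ\times\bbR$ and $\sigma=(m+\frac\tau2v)\,\omega$. For every divisor $D$ of degree $m$,
$$
d(m,\tau x)\le\|U^{D}-U^\sigma\|_* .
$$
\end{corollary}

\begin{proof}
Take points $z_i$ in the upper half-plane. In the group $\bbZ\times\cA$ we have
$$
(m,\tau x)=\Big(0,\tau x+\sum n_ig_{z_i}\Big)-\sum n_i(-1,g_{z_i}).
$$
By \eqref{subadd} and the two lemmas,
$$
d(m,\tI need to complete this proof and the remaining sections, so the text continues from the last display.

$$
d(m,\tau x)\le\Big\|\tau x+\sum n_ig_{z_i}\Big\|_*+2\sum|n_i|\,G(z_i).
$$
As $z_i\to x_i$ the right side tends to $\|\tau x+U^D\|_*$. Finally, $U^\sigma(x)=\mathrm{const}-\tau x$ on $E$, by \eqref{green} and \eqref{vel}.
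\end{proof}

\subsection{Approximation of a measure by a divisor}

\begin{lemma}\label{lround}
Let $\sigma$ be a finite real measure on $E$ with total mass $m\in\bbZ$. For every $k\ge0$ there is a divisor $D$ of degree $m$ such that
\begin{equation}\label{round}
\|U^D-U^\sigma\|_*\le C2^{-k\delta/2}+C\sum_{I\in\cD_k}\dist(\sigma(I),\bbZ).
\end{equation}
The constant does not depend on $\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma_l=\sum_{I\in\cD_l}\sigma(I)\delta_{x_I}$. The map $y\mapsto g_y$ is uniformly continuous on $E$. So we can fix $N>k$ with $\|U^{\sigma_N}-U^\sigma\|_*\le2^{-k\delta/2}$. Choose a point $x_*\in E$ and write
$$
\sigma_N=m\delta_{x_*}+\sum_{I\in\cD_k}\sigma(I)(\delta_{x_I}-\delta_{x_*})+\sum_{l=k+1}^N\sum_{I\in\cD_l}\sigma(I)(\delta_{x_I}-\delta_{x_{\hat I}}).
$$
We obtain $D$ by replacing each coefficient $\sigma(I)$ with an integer $n_I$. In the first sum we take the nearest integer. This produces the second term in \eqref{round}.

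In the double sum we use randomized rounding. Let the $n_I$ be independent, with values $\lfloor\sigma(I)\rfloor$ and $\lfloor\sigma(I)\rfloor+1$ and with mean $\sigma(I)$. Since $\|\cdot\|_*$ is a Hilbert seminorm, the mean of $\|\sum(n_I-\sigma(I))f_I\|_*^2$ is at most
$$
\frac14\sum_{l>k}\sum_{I\in\cD_l}\|f_I\|_*^2\le C2^{-k\delta},
$$
by Corollary \ref{csquare}. Some choice of the $n_I$ satisfies the same bound.
\end{proof}

\subsection{Pure point spectrum of the dynamics}

\begin{proof}[Proof of Theorem \ref{thmain}]
For $I\in\bigcup_l\cD_l$ consider the character
$$
\chi_I(m,\tau)=\exp\Big(2\pi i\int_I\big(m+\tfrac\tau2v\big)\,d\omega\Big)
$$
of $\bbZ\times\bbR$. Corollary \ref{cdiv} and Lemma \ref{lround} give, for every $k$,
\begin{equation}\label{final}
d:=d(m,\tau x)\le C2^{-k\delta/2}+C\sum_{I\in\cD_k}|\chi_I(m,\tau)-1| .
\end{equation}
So $d$ is as small as we wish on a suitable Bohr set. Since the $p_n$ are bounded, $\bbE|p_m(\tau)-p_0|\le Cd$.

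Let us pass to the diagonal entries. Put
$$
w(t)=\log p_m(t+\tau)-\log p_0(t),\qquad \Delta_n=q_{n+m}(\tau)-q_n .
$$
By \eqref{toda}, $2\dot w(0)=\Delta_0-\Delta_{-1}$ and $|\ddot w|\le C$. Also $\bbE|w(t)|\le d$ for all $t$. Taylor's formula gives $\bbE|\dot w(0)|\le2d/t+Ct$ for every $t>0$. Hence $\bbE|\Delta_n-\Delta_{n-1}|\le C\sqrt d$ for all $n$. Comparing $\Delta_0$ with the average of $\Delta_0,\dots,\Delta_{N-1}$, we get
$$
\bbE|\Delta_0|\le CN\sqrt d+2\e_N(\bbP),\qquad \e_N(\bbP)=\bbE\Big|\frac1N\sum_{n=0}^{N-1}q_n-\bar q\Big| .
$$
The functions $\e_N$ are continuous on the compact set $\cM(E)$. They satisfy $\e_{2N}\le\e_N$, and they tend to zero by \eqref{erg}. By Dini's theorem the convergence is uniform along powers of two. We choose first $N$, then $k$, and then a Bohr set on which the sum in \eqref{final} is small. This proves \eqref{main}.

Fix $\bbP\in\cM(E)$ and let $V_{m,\tau}\Phi=\Phi\circ\cS^mT_{\tau x}$. Consider the bounded functions $\Phi$ such that $V_{m,\tau}\Phi\to\Phi$ in $L^2(\bbP)$ whenever $\chi_I(m,\tau)\to1$ for every $I$. They form a shift invariant algebra. By the above estimates it contains $p_0$ and $q_0$, so it is dense in $L^2(\bbP)$.

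Consequently $V$ extends to a strongly continuous unitary representation of a compact Abelian group, the closure of $\{(\chi_I(m,\tau))_I\}$ in $\bbT^\infty$. Such a representation is a direct sum of characters. Each character of this group is a finite product of powers of the $\chi_I$.

If $E$ is nowhere dense, the endpoints of $I$ lie outside $E$. Then $\chi_I$ is a quotient of two characters, each of which is trivial or equals $e^{2\pi i(m\omega_j+\tau\eta_j)}$ for some $j$.
\end{proof}

\section{Toda lattice with regular initial data}

In this section $J$ is the matrix of Theorem \ref{thtoda}, $J(t)$ is the corresponding solution, and constants may depend on $J$. We work in the compact set of Jacobi matrices of norm at most $\|J\|$. Put
$$
u_n(t)=\log\capa E-\log p_n(t).
$$
These numbers are uniformly bounded from below.

Consider the averages of the point masses at $\cS^nJ(t)$ over $n\in I$, where $I$ is an interval, $|I|\to\infty$, and $t$ is arbitrary or averaged as well. \textit{Every weak limit of such averages is a shift invariant measure on $\cX(E)$.} Indeed, let $\phi\ge0$ be continuous and vanish near $E$. Then $\phi(J(t))$ has finite rank and its trace does not depend on $t$. Hence $\bbE\phi(J)_{00}=0$ for the limit measure, and $\phi(J)=0$ almost surely.

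\begin{lemma}\label{lcone}
Uniformly in $|t|\le T$, we have $\sum_{|n|\le T}u_n(t)\le o(T)$ as $T\to\infty$.
\end{lemma}

\begin{proof}
First, for every $\e>0$ there is $C_\e$ such that
\begin{equation}\label{lower}
\sum_{n\in I}u_n(t)\ge-\e|I|-C_\e
\end{equation}
for all intervals $I$ and all $t$. Otherwise a limit measure as above would satisfy $\bbE\log p_0\ge\log\capa E+\e$, by upper semi-continuity. This contradicts Lemma \ref{lkot}.

Let $T$ be an integer. Fix an integer $a\ge1$, put $k=aT$, and consider
$$
W(t)=\frac1k\sum_{N=k}^{2k-1}\ \sum_{|n|\le N}u_n(t).
$$
By \eqref{reg}, $W(0)=o(T)$. By \eqref{toda},
$$
\dot W=\frac1{2k}\sum_{N=k}^{2k-1}(q_{-N-1}-q_N),\qquad |\ddot W|\le C/k,
$$
the second bound holding because the sum for $\ddot W$ telescopes.

By \eqref{reg} and \eqref{lower}, the sum of $u_n(0)$ over each of the blocks $[k,2k-1]$ and $[-2k,-k-1]$ is $o(T)$. Hence the limit measures for these blocks satisfy \eqref{zero}, and so $\bbE q_0=\bar q$ for them. Therefore $\dot W(0)=o(1)$, and
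$$
W(t)\le CT/a+o(T),\qquad |t|\le T .
$$
On the other hand, \eqref{lower} gives $W(t)\ge\sum_{|n|\le T}u_n(t)-o(T)$. The constant $C$ does not depend on $a$, which is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thtoda}]
Average the point masses at $\cS^nJ(t)$ over $|n|\le T$, $|t|\le T$. Any weak limit as $T\to\infty$ is carried by $\cX(E)$ and is invariant under the shift and the flow. By Lemma \ref{lcone} and upper semi-continuity, it satisfies $\bbE\log p_0\ge\log\capa E$. By Lemma \ref{lkot} it belongs to $\cM(E)$. The function under the expectation in \eqref{main} is continuous, so the theorem follows from \eqref{main}.
\end{proof}

\section{Orthogonal polynomials and M\"obius maps}\label{secop}

Let $J_s$ be the Jacobi matrix of $\nu_s$, with coefficients $q_n$, $n\ge0$, and $p_n$, $n\ge1$. We extend it to $\bbZ$ by zero coefficients. By a \textit{logarithmic limit} of $\nu_s$ we mean a weak limit point of the measures
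$$
\frac1{\log N}\sum_{n=1}^N\frac1n\,\delta_{\cS^nJ_s}.
$$
It is a shift invariant probability measure. It is carried by $\cX(E_s)$, since $\phi(J_s)_{nn}=0$ for $n\ge0$ whenever $\phi$ vanishes on $E_s$.

\begin{lemma}\label{lmob}
For almost every $s$ with $1/s\notin E$, all logarithmic limits of $\nu_s$ are invariant under the Toda flow.
\end{lemma}

\begin{proof}
Let $\Phi$ be a real polynomial in finitely many coefficients. Its derivative $\dot\Phi$ along \eqref{toda} is again such a polynomial. Fix a compact interval $\Sigma$ of admissible values of $s$, and put
$$
\Phi_n(s)=\Phi(\cS^nJ_s),\qquad Y_n(s)=\dot\Phi(\cS^nJ_s).
$$
Constants may now depend on $\Phi$ and $\Sigma$. These functions are uniformly bounded. By formulas \eqref{master} of the Appendix,
$$
\partial_s\Phi_n=2nY_n+O(1),\qquad \partial_sY_n=O(n).
$$
Integration by parts gives $|\int_\Sigma Y_nY_k\,ds|\le Ck/n$ for $1\le k\le n$. Hence
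$$
\int_\Sigma\Big(\frac1{\log N}\sum_{n=1}^N\frac{Y_n}n\Big)^2ds\le\frac C{\log^2N}\sum_{1\le k\le n\le N}\frac1{n^2}\le\frac C{\log N}.
$$
So the logarithmic averages of $Y_n(s)$ tend to zero for almost every $s$ along $N_i=\lfloor e^{i^2}\rfloor$. Since $\log N_{i+1}/\log N_i\to1$, they tend to zero along all $N$.

There are countably many monomials. Thus, for almost every $s$, every logarithmic limit satisfies $\bbE\dot\Phi=0$ for all $\Phi$. Then all derivatives of $t\mapsto\bbE\Phi(J(t))$ vanish at $t=0$. This function is real analytic, since \eqref{toda} is a polynomial equation in $\ell^\infty$ and its solutions are uniformly bounded. Hence it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thop}]
The set $E_s$ is a H\"older set. Indeed, Green functions are conformally invariant, and near $E$ the Green functions of $\Omega$ with two different poles are comparable by the maximum principle.

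Next, $\nu_s$ is regular. We use the following criterion \cite[Theorem 3.2.3]{ST}. A measure $\nu$ whose support $E$ is regular for the Dirichlet problem is regular if and only if
$$
\max_E|P|\le e^{o(n)}\|P\|_{L^2(\nu)}
$$
for all polynomials $P$ of degree at most $n$. For such $P$ write $P(x/(1-sx))=\tilde P(x)/(1-sx)^n$, where $\deg\tilde P\le n$. Given $\e>0$, choose a polynomial $Q$ with $e^{-\e}\le|(1-sx)Q(x)|\le e^\e$ on $E$. The criterion, applied to $\tilde PQ^n$, gives
$$
\max_{E_s}|P|\le e^{2\e n+o(n)}\|P\|_{L^2(\nu_s)} .
$$
Since $\e$ is arbitrary, $\nu_s$ is regular.

Thus the arithmetic means of $\log p_n$ tend to $\log\capa E_s$, and so do the logarithmic means. By upper semi-continuity and Lemma \ref{lkot}, every logarithmic limit of $\nu_s$ satisfies \eqref{zero} for $E_s$. By Lemma \ref{lmob}, for almost every $s$ all of them belong to $\cM(E_s)$. It remains to apply \eqref{main} with $\tau=0$.
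\end{proof}

\section{Appendix: Variation of the recurrence coefficients}

\begin{lemma}
The recurrence coefficients of $\nu_s$ satisfy
\begin{equation}\label{master}
\begin{aligned}
\partial_sp_n&=n\,p_n(q_n-q_{n-1})+2p_nq_{n-1},\\
\partial_sq_n&=2n\,(p_{n+1}^2-p_n^2)+q_n^2+p_{n+1}^2+3p_n^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_n$ be the total mass of the measure
$$
\frac1{n!}\prod_{i<k}(x_i-x_k)^2\,d\nu_s(x_1)\cdots d\nu_s(x_n),
$$
with $Z_0=1$. Let $\langle\cdot\rangle_n$ be the average with respect to the normalized measure, and let $X=\sum x_i$. We use the classical formulas for this ensemble:
$$
p_n^2=\frac{Z_{n+1}Z_{n-1}}{Z_n^2}=\langle X^2\rangle_n-\langle X\rangle_n^2,\qquad
\Big\langle\sum_i\phi(x_i)\Big\rangle_n=\sum_{k=0}^{n-1}\phi(J_s)_{kk}.
$$
As $s$ varies, each point moves with velocity $\partial_sx_i=x_i^2$. So the logarithmic derivative of $\prod_{i<k}(x_i-x_k)^2$ is $2(n-1)X$. Therefore
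$$
\partial_s\log Z_n=2(n-1)\sum_{k=0}^{n-1}q_k,\qquad
\partial_s\sum_{k=0}^{n-1}q_k=\sum_{k=0}^{n-1}(J_s^2)_{kk}+2(n-1)p_n^2 .
$$
The second difference in $n$ of the first identity and the first difference of the second one give \eqref{master}.
\end{proof}

\end{document}
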